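# Classification and construction of blowup solutions for Liouville systems without strong interaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Liouville system
$$-\Delta u_i=\sum_{j=1}^n a_{ij}\rho_j\Big(\frac{h_je^{u_j}}{\int_M h_je^{u_j}}-1\Big),\qquad i=1,\dots,n,$$
on a closed surface, where $A=(a_{ij})$ is symmetric and invertible and has positive entries. The strong interaction condition of Lin and Zhang is not assumed, so the components may blow up at different rates and at different points. We prove a uniform pointwise estimate, show that each blowup point carries one tower of concentric bubbles, and find the algebraic rule that ties the towers together. Conversely, for almost every direction of blowup, every family of towers obeying this rule is realized, on every surface and for all positive $h_j\in C^1$. For positive definite $A$ this identifies, up to codimension two, the parameters at which all components can concentrate.

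**MSC:** 35J47, 35B44, 35J61

## 1 Introduction

Let $(M,g)$ be a closed connected surface of area one, for instance a flat torus. This paper is about the system
$$-\Delta u_i=\sum_{j=1}^n a_{ij}\rho_j\Big(\frac{h_je^{u_j}}{\int_M h_je^{u_j}}-1\Big),\qquad \int_Mu_i=0,\qquad i\in I=\{1,\dots,n\},\tag{1.1}$$
where $\rho_j>0$ and $0<h_j\in C^1(M)$. It arises for point vortices, for Chern–Simons models with several Higgs fields, and in multi-species chemotaxis. The usual hypothesis is

$\mathcal H_1$: $A$ is symmetric, nonnegative, irreducible and invertible.

The blowup theory of (1.1) has been developed mainly for *fully bubbling* solutions, in which all components concentrate at the same points and at the same scale. Lin and Zhang [17] proved that nothing else happens under the strong interaction condition

$\mathcal H_2$: $a^{ii}\le0$, $a^{ij}\ge0$ for $i\ne j$, and $\sum_ja^{ij}\ge0$, where $(a^{ij})=A^{-1}$.

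Fully bubbling solutions are analyzed in [16, 18, 12, 10, 1]. They were constructed by Huang [11] with one bubble and by Cheng, Li and Zhang [5] with several.

Condition $\mathcal H_2$ is restrictive: it excludes every positive definite matrix. Lin and Zhang pointed out in [17] that without it different kinds of blowup could coexist and make the critical set very complicated. Our aim is to decide which kinds occur, and in which combinations. The classification assumes

$\mathcal H_+$: $A$ is symmetric and invertible, and all $a_{ij}>0$.

These matrices form an open dense subset of those satisfying $\mathcal H_1$. The construction needs only $\mathcal H_1$.

### 1.1 Profile of blowup solutions

Normalize the Green function by $-\Delta G(\cdot,p)=2\pi(\delta_p-1)$ and $\int_M G(\cdot,p)=0$, and write $Gf=\int_MG(\cdot,x)f(x)\,dV$. Put
$$c_i=c_i(u)=\log\Big(\frac{2\pi}{\rho_i}\int_Mh_ie^{u_i}\Big).$$
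Then (1.1) becomes
$$u=AG\mu,\qquad \mu_i=h_ie^{u_i-c_i},\qquad \rho_i=2\pi\int_M\mu_i.\tag{1.2}$$

**Definition 1.1.** Solutions $u^k$ with parameters $\rho^k\to\rho^*\in(0,\infty)^n$ form a *blowup sequence* if there are distinct points $p_1,\dots,p_N$ and nonzero vectors $\sigma^1,\dots,\sigma^N$, the *local masses*, such that
$$\mu_i^k\rightharpoonup\sum_{t=1}^N\sigma_i^t\delta_{p_t}\qquad(i\in I).$$
The sequence has *direction* $c\in(0,\infty)^n$ if $c(u^k)/L_k\to c$ for some $L_k\to\infty$.

As in [5], every component concentrates, but now some $\sigma_i^t$ may vanish.

For $K\subset I$, let $\sigma_K$ be $\sigma$ with the entries outside $K$ replaced by zero. Set
$$\Lambda(\sigma)=4\sum_i\sigma_i-\sigma\cdot A\sigma,\qquad\Lambda_K(\sigma)=\Lambda(\sigma_K).$$

**Definition 1.2.** Let $\sigma\in[0,\infty)^n$ have support $J\neq\emptyset$, and let $T\in(0,\infty)^J$ take the values $T_{(1)}>\dots>T_{(r)}$. The *levels* are $I_\ell=\{i\in J:T_i=T_{(\ell)}\}$. Put $J_0=\emptyset$ and $J_\ell=I_1\cup\dots\cup I_\ell$. The pair $(\sigma,T)$ is a *tower* if
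$$\Lambda_{J_\ell}(\sigma)=0\quad(1\le\ell\le r),\qquad \Lambda_K(\sigma)\ge0\quad(K\subset J).$$
It is *strict* if $\Lambda_K(\sigma)>0$ for every nonempty $K\subset J$ other than the $J_\ell$, and $a_{ii}>0$ whenever $\{i\}$ is a level. Its *heights* are
$$H_i=\max_{z\ge0}P_i(z),\qquad P_i(z)=\sum_{j\in J}a_{ij}\sigma_j\min(z,T_j)-2z\qquad(i\in I).$$

A tower describes a point at which component $j$ has mass $\sigma_j$, located at radius $e^{-LT_j}$. The rule tying different points together is that a component concentrates only where its height is largest.

**Definition 1.3.** For $c\in(0,\infty)^n$, let $\mathcal T(c)$ be the set of towers with
$$H_i=c_i\quad(i\in J),\qquad H_i\le c_i\quad(i\notin J).$$
An element of $\mathcal T(c)$ is *regular* if it is strict, satisfies $H_i<c_i$ for $i\notin J$, and is *nondegenerate*. The last word means that $(H_i)_{i\in J}$ are local coordinates on the manifold of nearby towers with the same levels.

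Nondegeneracy is an explicit linear condition. It always holds when $A$ is positive definite (Lemma 2.1).

The location of the points is governed by
$$\Phi(p)=\sum_{t,i}\sigma_i^t\log h_i(p_t)+\frac12\sum_{t,t'}(\sigma^t\cdot A\sigma^{t'})\,G^*(p_t,p_{t'}).$$
Here $G^*=G$ off the diagonal, and $G^*(p,p)=\lim_{x\to p}\big(G(x,p)+\log d(x,p)\big)$.

### 1.2 Statement of main results

**Theorem 1.1.** *Assume $\mathcal H_+$. There is a semialgebraic cone $\mathcal Z\subset(0,\infty)^n$ of dimension at most $n-1$, depending only on $A$, with the following property. For $c\notin\mathcal Z$ the set $\mathcal T(c)$ is finite, and for every $M$ and all positive $h_i\in C^1(M)$ these statements are equivalent:*

1. *$\sigma^1,\dots,\sigma^N$ are the local masses of a blowup sequence of direction $c$.*
2. *Each $\sigma^t$ is the mass of a tower in $\mathcal T(c)$, and $\sum_t\sigma^t$ has positive entries.*

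The two implications follow from the next two theorems, which make no genericity assumption on $c$.

**Theorem 1.2.** *Assume $\mathcal H_+$. Let $u^k$ solve (1.1) with bounded $\rho^k$ and $\|u^k\|_\infty\to\infty$. Along a subsequence there are points $p^k_1,\dots,p_N^k$ with distinct limits, and radii $\varepsilon_j^{t,k}\in(0,1)$, such that*
$$u_i^k(x)=-\sum_{t=1}^N\sum_{j=1}^na_{ij}\sigma_j^{t,k}\log\big(\varepsilon_j^{t,k}+d(x,p_t^k)\big)+O(1)\quad\text{uniformly on }M.\tag{1.3}$$
*Here $\sigma_j^{t,k}$ is the mass of $\mu_j^k$ in a small coordinate disc of fixed radius around $p_t^k$.*

*If $u^k$ is a blowup sequence, then each $\sigma^t$ is the mass of a tower, and $(p_1,\dots,p_N)$ is a critical point of $\Phi$. If it has direction $c$, then $(\sigma^t,T^t)\in\mathcal T(c)$, where $T_j^t=\lim L_k^{-1}\log(1/\varepsilon_j^{t,k})$.*

**Theorem 1.3.** *Assume $\mathcal H_1$. Let $(\sigma^t,T^t)$, $1\le t\le N$, be regular elements of $\mathcal T(c)$, with repetitions allowed. Let $\mathcal S$ be either*

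1. *the set of minimum points of $\Phi$, provided $\sigma^t\cdot A\sigma^{t'}>0$ for $t\ne t'$; or*
2. *an isolated critical point of $\Phi$ with nonzero Brouwer index.*

*Then for all large $L$ there are $\rho^L=2\pi\sum_t\sigma^t+O(1/L)$, configurations $p^L$ with $\operatorname{dist}(p^L,\mathcal S)\to0$, and solutions $u^L$ of (1.1) with $c(u^L)=Lc$, such that $\mu_i^L-\sum_t\sigma_i^t\delta_{p_t^L}\rightharpoonup0$ and*
$$u_i^L(x)=-\sum_{t}\sum_{j:\,\sigma_j^t>0}a_{ij}\sigma_j^t\log\big(e^{-LT_j^t}+d(x,p_t^L)\big)+O(1).$$

For positive definite matrices the result can be stated in terms of $\rho$ alone.

**Corollary 1.4.** *Assume $\mathcal H_+$ and let $A$ be positive definite. There is a countable union $\mathcal N$ of semialgebraic sets of dimension at most $n-2$, depending only on $A$, such that the following holds for every $M$ and $h$. A vector $\rho^*\in(0,\infty)^n\setminus\mathcal N$ is the limit parameter of a blowup sequence if and only if $\rho^*/2\pi$ is a sum of masses of towers in a single set $\mathcal T(c)$.*

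In the example raised by Lin and Zhang there is no exceptional set.

**Corollary 1.5.** *Let $A=\begin{pmatrix}1&a\\a&1\end{pmatrix}$ with $0<a<1$. For every $M$ and $h$, a vector $\rho^*\in(0,\infty)^2$ is the limit parameter of a blowup sequence if and only if*
$$\rho^*=2\pi N_0\,\sigma+8\pi(N_1,N_2)$$
*for some integers $N_0,N_1,N_2\ge0$ and some $\sigma\in(0,4]^2$ with $\Lambda(\sigma)=0$.*

Apart from the restriction $\sigma_i\le4$, this is the set anticipated in the introduction of [17].

**Remark 1.6.** Towers with $n$ levels occur. Let $a_{ii}=1$ and $a_{ij}=a\in(0,\frac12)$ for $i\neq j$. For $\sigma_i=4(1-2a)^{i-1}$ one has
$$\Lambda_K(\sigma)=2a\sum_{i\in K,\ j\notin K,\ j<i}\sigma_i\sigma_j.$$
So any $T_1>\dots>T_n$ gives a strict nondegenerate tower. Theorem 1.3 then produces, for any $h$, solutions with $n$ different scales at each of $N$ points.

**Remark 1.7.** A fully bubbling point is a strict tower with $J=I$ and one level. It is nondegenerate exactly when $\sum_{i,j}a^{ij}\ne0$, which holds under $\mathcal H_2$. For such towers, [5] assumes a compatibility relation between the numbers $h_i(p_t)$, derived in [10] for a non-tangential approach of $\rho^k$. We impose no such condition on $\rho^L$, and we let the local masses adjust by $O(1/L)$. Accordingly we do not claim the sharp estimates of [5].

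**Remark 1.8.** Estimate (1.3) is the analogue of Li's estimate [14] for one equation, and of the estimate in [16] for fully bubbling solutions. Concentric bubbles have been constructed for systems with negative couplings, such as Toda systems [20, 2]. The analysis in [13] treats several scales for a scalar equation that corresponds to a matrix of rank one.

**Remark 1.9.** Two cases are left open. We do not decide in general whether non-regular elements of $\mathcal T(c)$ are realized. We also do not construct solutions in which some component keeps a diffuse mass, although (1.3) covers them.

The proofs meet three difficulties.

First, bubbles could cluster on a background formed by the remaining components. We exclude this by running the isoperimetric argument of Chanillo and Kiessling [4] in the presence of Dirac masses.

Second, a component of small mass can spread over a long range of scales. A concavity argument shows that its mass times the logarithmic length of that range stays bounded.

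Third, in the construction every level of every tower brings a nearly free dilation. We use a Lyapunov–Schmidt reduction in the manner of [8, 9, 5], but we prescribe $c(u)$ and treat $\rho$ as unknown. The dilations are then fixed by algebraic equations, and only the points remain in the reduced problem.

### 1.3 Notations

- The indices $i,j$ label components, $t$ labels points, and $\ell$ labels levels. Products such as $\nu\phi$ are taken componentwise.
- $y=y_p(x)$ are isothermal coordinates centered at $p$, with $g=e^{\varphi_p}|dy|^2$ and $\varphi_p(0)=0$. We take them from the constant curvature metric conformal to $g$, so that up to an orthogonal transformation they depend smoothly on $p$.
- In these coordinates $G=-\log|y-y'|+R_p(y,y')$ with $R_p$ smooth, and $G^*(x,x)=R_p(y,y)+\frac12\varphi_p(y)$.
- $r_0<1$ is a small radius for which the discs $|y_{p_t}|\le2r_0$ are disjoint.
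- $\partial_{t,b}$, $b=1,2$, is the derivative with respect to $p_t$ in the direction $\partial_{y_b}$.
- $O_{\exp}$ denotes a quantity bounded by $Ce^{-\delta L}$ for some $\delta>0$. It absorbs powers of $L$.

## 2 Blowup Analysis and Proof of Theorem 1.2

### 2.1 Elementary properties of towers

For a tower and $i\in I_\ell$, put
$$\gamma_i=2-(A\sigma_{J_{\ell-1}})_i,\qquad d_i=(A\sigma_{J_\ell})_i-2.\tag{2.1}$$

**Lemma 2.1.** *Suppose that the tower is strict or that $\mathcal H_+$ holds. Then $\gamma_i,d_i>0$, and for $i\in J$ the function $P_i$ attains its maximum only at $T_i$. Near $\sigma$, the equations $\Lambda_{J_\ell}=0$ define a manifold $\mathcal M\subset\mathbb R^J$ of dimension $|J|-r$.*

*A strict tower is nondegenerate if and only if the system*
$$\sum_{j\in J}a_{ij}\min(T_i,T_j)\xi_j+\alpha_\ell d_i+\sum_{\ell'>\ell}\alpha_{\ell'}(A\sigma_{I_{\ell'}})_i=0\qquad(i\in I_\ell),\tag{2.2}$$
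$$\sum_{i\in I_\ell}d_i\xi_i+\sum_{i\in J_{\ell-1}}(A\sigma_{I_\ell})_i\,\xi_i=0,\tag{2.3}$$
*for $1\le \ell\le r$, has only the solution $\xi=0$, $\alpha=0$. This is so when $A$ is positive definite.*

**Proof.** We have
$$\Lambda_{J_{\ell-1}\cup\{i\}}=\sigma_i(2\gamma_i-a_{ii}\sigma_i),\qquad \Lambda_{J_\ell\setminus\{i\}}=\sigma_i(2d_i-a_{ii}\sigma_i).$$
Both are nonnegative, and in a strict tower both are positive when $a_{ii}=0$. Hence $\gamma_i,d_i>0$.

The function $P_i$ is concave, with slope $d_i$ just before $T_i$ and slope $-\gamma_i$ just after. So $H_i=P_i(T_i)$, and the left side of (2.2) is its variation under $\delta\sigma=\xi$, $\delta T_{(\ell)}=\alpha_\ell$. The left side of (2.3) is the variation of $-\frac12(\Lambda_{J_\ell}-\Lambda_{J_{\ell-1}})$. These $r$ linear forms are triangular, hence independent.

Multiplying (2.2) by $\xi_i$, summing and using (2.3) gives
$$\sum_\ell(T_{(\ell)}-T_{(\ell+1)})\,\xi_{J_\ell}\cdot A\xi_{J_\ell}=0,\qquad T_{(r+1)}=0.$$
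If $A$ is positive definite, then $\xi=0$, and (2.2) gives $\alpha_r=\dots=\alpha_1=0$ in turn. $\square$

When $J=I$ and $r=1$, the system has a nonzero solution exactly when $d\cdot A^{-1}d=0$. Since $d\cdot A^{-1}d=4\sum a^{ij}$, this proves the criterion in Remark 1.7.

### 2.2 The Pohozaev identity

We use the symmetrized form of the identity, as in [21]. For a smooth vector field $X$, the kernel
$$K_X(x,x')=X(x)\cdot\nabla_xG+X(x')\cdot\nabla_{x'}G$$
is bounded. In a chart its singular part is $-(X(y)-X(y'))\cdot(y-y')/|y-y'|^2$. Since $A$ is symmetric,
$$\int_MF\cdot X(AGF)=\frac12\iint K_X\,F(x)\cdot AF(x')\qquad\text{for }F\in C(M)^n.\tag{2.4}$$
Define
$$\mathcal P_X(F)=\sum_i\int_M(\operatorname{div}X+X\log h_i)F_i+\frac12\iint K_X\,F(x)\cdot AF(x').$$
From $\int\operatorname{div}(\mu_iX)=0$, every solution of (1.2) satisfies
$$\mathcal P_X(\mu)=0.\tag{2.5}$$

**Lemma 2.2.** *Let $0\le F^k\rightharpoonup\sum_t\sigma^t\delta_{p_t}$ with $\Lambda(\sigma^t)=0$. If $X=\partial_{y_b}$ near $p_t$ and $X=0$ near the other points, then $\mathcal P_X(F^k)\to\partial_{t,b}\Phi(p)$.*

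**Proof.** The kernel $K_X$ is continuous near each pair $(p_{t'},p_{t''})$, so we may pass to the limit. Near $p_t$ we have $\operatorname{div}X=\partial_b\varphi_{p_t}$, and $\sum_i\sigma_i^t=\frac14\sigma^t\cdot A\sigma^t$. Thus this term and the term with $R_{p_t}$ add up to the derivative of $\frac12(\sigma^t\cdot A\sigma^t)G^*(p_t,p_t)$. The remaining terms are the derivatives of the rest of $\Phi$. $\square$

### 2.3 Rescaled limits

For the rest of Section 2, let $u^k$ be as in Theorem 1.2. We pass to subsequences freely, often drop $k$, and write $|\mu|=\sum_i\mu_i$. The total mass is bounded, so Green's formula gives
$$|\mu|\le C\varepsilon^{-2}\text{ on }B(x,2\varepsilon)\quad\Longrightarrow\quad|\nabla u|\le C'\varepsilon^{-1}\text{ on }B(x,\varepsilon).\tag{2.6}$$
The following selection is standard; compare [15].

**Lemma 2.3.** *There are finitely many points $x_a$ and radii $\varepsilon_a\to0$ such that $d(x_a,x_b)/\varepsilon_a\to\infty$ for $a\ne b$, and*
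$$\int_{B(x_a,\varepsilon_a)}|\mu|\ge c_0>0,\qquad|\mu(x)|\le C\max_a\big(\varepsilon_a+d(x,x_a)\big)^{-2}.\tag{2.7}$$

**Proof.** Since $\|u\|_\infty\to\infty$, we have $\max|\mu|\to\infty$. Let $x_1$ maximize $|\mu|$. Suppose a set $\Sigma$ has been chosen and $\max d(\cdot,\Sigma)^2|\mu|\to\infty$. Then add a point where this maximum is attained. In each case put $\varepsilon_a=|\mu(x_a)|^{-1/2}$.

For fixed $R$ and large $k$ we have $|\mu|\le2\varepsilon_a^{-2}$ on $B(x_a,R\varepsilon_a)$. With the choice of the points, this gives the separation. By (2.6) it also gives the lower bound on the mass, with $c_0$ independent of $a$. So the process stops, and the upper bound follows. $\square$

Fix one of the points $x_a$ and any $\lambda_k\to0$. Push the measures $\mu_i\,dV$ forward by $Y=y_{x_a}/\lambda_k$. Let $S$ be the set of finite limits of the images of those $x_b$ with $\varepsilon_b/\lambda_k\to0$. By (2.6) and (2.7), the measures converge vaguely to
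$$\hat\mu_i=\sum_{z\in S}\hat\sigma_i^z\delta_z+f_i\,dY,\qquad\hat\sigma^z\ne0,$$
with $f_i=O(|Y|^{-2})$ at infinity. Each $f_i$ is either identically zero, or positive and smooth off $S$ with
$$\nabla\log f_i(Y)=-\sum_ja_{ij}\int\frac{Y-Y'}{|Y-Y'|^2}\,d\hat\mu_j(Y').\tag{2.8}$$
Mass escaping to infinity does not contribute to (2.8), because the kernel decays.

**Lemma 2.4.** *We have $\Lambda(\hat\mu(\mathbb R^2))=0$, and $S$ has at most one point. The $f_i$ are radial about a common center, which is the point of $S$ when $S\neq\emptyset$.*

**Proof.** **Step 1. Pohozaev identities.** Let $X$ be compactly supported, and equal to a multiple of $Y$ plus a constant near each point of $S$. Apply (2.5) to $\lambda_kX(y/\lambda_k)$. The limit kernel is bounded, vanishes at infinity, and is continuous almost everywhere for the limit product measure. Hence
$$\sum_i\int\operatorname{div}X\,d\hat\mu_i=\frac12\sum_{i,j}a_{ij}\iint\frac{(X(Y)-X(Y'))\cdot(Y-Y')}{|Y-Y'|^2}\,d\hat\mu_i\,d\hat\mu_j.$$
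Take $X=\chi(|Y-z|/R)(Y-z)$ with a cutoff $\chi$, and let $R\to0$ or $R\to\infty$. Dominated convergence gives
$$\Lambda(\hat\sigma^z)=0,\qquad\Lambda(\hat\sigma+m)=0,$$
where $\hat\sigma=\sum_z\hat\sigma^z$ and $m_i=\int f_i$.

**Step 2. The isoperimetric inequality.** Suppose $f_i\not\equiv0$, and let $v=\log f_i$. Then $-\Delta v=2\pi\sum_ja_{ij}\hat\mu_j$. Moreover $v\to+\infty$ at $S$ and $v\to-\infty$ at infinity. Since $\Delta v<0$, the critical set of $v$ is null, so $\mathsf a(s)=|\{v>s\}|$ is locally absolutely continuous.

Put $R_j(a)=\sup_{|E|=a}\int_Ef_j$. For almost every $s$,
$$4\pi \mathsf a(s)\le\int_{\{v=s\}}|\nabla v|\int_{\{v=s\}}\frac1{|\nabla v|}\le-2\pi \mathsf a'(s)\Big((A\hat\sigma)_i+\sum_ja_{ij}R_j(\mathsf a(s))\Big).$$
Multiply by $e^s$ and integrate. Since $\int \mathsf a(s)e^sds=m_i$ and $e^s\mathsf a'(s)=\frac d{ds}R_i(\mathsf a(s))$, we get
$$2m_i\le m_i(A\hat\sigma)_i+\sum_ja_{ij}\int_0^\infty R_j\,dR_i.$$
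By the symmetry of $A$, summation gives $2\sum m_i\le m\cdot A\hat\sigma+\frac12m\cdot Am$. Equivalently, $\Lambda(\hat\sigma+m)\le\Lambda(\hat\sigma)$. With Step 1,
$$0\le\Lambda(\hat\sigma)=-\sum_{z\ne z'}\hat\sigma^z\cdot A\hat\sigma^{z'}.$$
All $a_{ij}$ are positive. So $|S|\le1$, and every inequality above is an equality.

In particular, the superlevel sets of $v$ are discs with $|\nabla v|$ constant on their boundaries. Thus $f_i$ is radial and strictly decreasing. Equality in $\int_{\{v>s\}}f_j\le R_j(\mathsf a(s))$ makes the centers coincide. If $S\ne\emptyset$, the center is the point where $f_i$ is infinite. $\square$

### 2.4 Proof of Theorem 1.2

**Step 1. There are no clusters.** If $d(x_a,x_b)\to0$ for some $a\ne b$, take $\lambda_k=d(x_a,x_b)$. Then $|S|\ge2$, contradicting Lemma 2.4. So the points $x_a$ have distinct limits, and we rename them $p_t^k$.

By (2.6), (2.7) and Green's formula, $u=O(1)$ away from these points, and $|\nabla u|\le C/|y|$ for $|y|\le r_0$ in the chart at $p_t^k$.

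**Step 2. The pointwise estimate.** Fix $t$, and put $s=\log|y|$ and $s_0=\log r_0$. Let $M_j(s)$ be the mass of $\mu_j$ in $\{|y|<e^s\}$, let $q_j=M_j'$, and let $\sigma_j^{t,k}=M_j(s_0)$. Define
$$w_i(s)=2s-c_i^k+\sum_ja_{ij}\int_s^{s_0}M_j,\qquad c^k=c(u^k).$$
The circular average of $u_i$ has $s$-derivative $-\sum_ja_{ij}M_j+O(e^{2s})$, and $u_i$ has bounded oscillation on circles. Therefore
$$u_i=w_i-2s+c_i^k+O(1),\qquad C^{-1}e^{w_i}\le q_i\le Ce^{w_i},\qquad w_i\le C.\tag{2.9}$$
Since $a_{ii}>0$, we also have $w_i''\le-C^{-1}e^{w_i}$.

Let $s_i$ maximize $w_i$ on $(-\infty,s_0]$. We claim that
$$\int_{-\infty}^{s_0}|s-s_i|\,q_i\,ds\le C.\tag{2.10}$$
Put $E=e^{w_i(s_i)}$. On one side of $s_i$, let $b$ be the length of the interval where $w_i\ge w_i(s_i)-1$. Integrating $w_i''\le-C^{-1}E$ twice over that interval gives $Eb^2\le C$. Beyond it, concavity gives $w_i\le w_i(s_i)-|s-s_i|/b$. So this side contributes at most $CEb^2$ to the integral, which proves (2.10).

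Set $\varepsilon_j^{t,k}=e^{s_j}$ and $T_j^k=-s_j$. By (2.10),
$$\int_s^{s_0}M_j=\int_{-\infty}^{s_0}\big(s_0-\max(s,s')\big)q_j(s')\,ds'=-\sigma_j^{t,k}\max(s,s_j)+O(1).$$
With (2.9), this proves (1.3). It also gives
$$w_i(-z)=\sum_ja_{ij}\sigma_j^{t,k}\min(z,T_j^k)-2z-c_i^k+O(1).\tag{2.11}$$

**Step 3. The local masses.** Now let $u^k$ be a blowup sequence. Write $\sigma=\sigma^t$, with support $J$. For $i\in J$, (2.10) shows that the mass of $q_i$ is tight around $s_i$. Hence $T_i^k\to\infty$ and $w_i(s_i)=O(1)$.

We may assume that each difference $T_i^k-T_j^k$ converges in $[-\infty,\infty]$. Grouping the indices with bounded differences divides $J$ into sets $I_1,\dots,I_r$, deepest first. Let $J_\ell$ be their partial unions.

Rescale at the radius of $I_\ell$. The limit consists of the atom $\sigma_{J_{\ell-1}}$ at the origin and densities $f_i$ of mass $\sigma_i$, $i\in I_\ell$. By Lemma 2.4, $\Lambda_{J_\ell}(\sigma)=0$ and the limit is radial.

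Let $\hat M_i(s)$ be the mass of $f_i$ within distance $e^s$ of the center. Then (2.8) reads
$$\hat M_i''=\hat M_i'\Big(2-(A\sigma_{J_{\ell-1}})_i-\sum_{j\in I_\ell}a_{ij}\hat M_j\Big).$$
Integration gives $2\sigma_i=\sum_{j\in J}a_{ij}\pi_{ij}$. Here $\pi_{ij}$ equals $\sigma_i\sigma_j$, $\int\hat M_j\,d\hat M_i$ or $0$, according as $j$ lies in a deeper, the same or a shallower group. Since $\pi_{ij}+\pi_{ji}=\sigma_i\sigma_j$,
$$\Lambda_K(\sigma)=2\sum_{i\in K,\ j\in J\setminus K}a_{ij}\pi_{ij}\ge0\qquad(K\subset J).$$
So $\sigma$ is the mass of a tower with levels $I_\ell$. Lemma 2.2 and (2.5) give $\nabla\Phi(p)=0$.

**Step 4. The heights.** For $i\in J$, (2.11) at $z=T_i^k$ gives
$$c_i^k=\sum_{j\in J}a_{ij}\sigma_j\min(T_i^k,T_j^k)-2T_i^k+o(T_i^k).\tag{2.12}$$
Since $d_i>0$, it follows that
$$C^{-1}T_i^k\le c_i^k\le CT_i^k\qquad(i\in J).\tag{2.13}$$

If $c^k/L_k\to c$, we may therefore assume $T^k/L_k\to T\in(0,\infty)^J$. The nonempty superlevel sets of $T$ are among the $J_\ell$, so $(\sigma,T)$ is a tower. By (2.11) and $w_i\le C$, we have $P_i\le c_i$ for all $i\in I$. By (2.12), $P_i(T_i)=c_i$ for $i\in J$. Thus $(\sigma,T)\in\mathcal T(c)$. $\square$

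## 3 Lyapunov–Schmidt Reduction

In this section and in Section 4.1 we assume the hypotheses of Theorem 1.3.

### 3.1 The limit systems

Let $K=I_\ell$ be a level of a strict tower. For $\tilde\sigma\in\mathcal M$ near $\sigma$, define $\gamma_i$ and $d_i$ by (2.1) with $\tilde\sigma$ in place of $\sigma$. In the variable $s=\log|Y|$, the profile of this level solves
$$w_i'=\gamma_i-\sum_{j\in K}a_{ij}M_j,\qquad q_i=e^{w_i},\qquad M_i(s)=\int_{-\infty}^sq_i,\qquad M_i(\infty)=\tilde\sigma_i\tag{3.1}$$
for $i\in K$. For $\ell=1$, the functions $v_i(Y)=w_i(\log|Y|)-2\log|Y|$ form a smooth entire solution of a Liouville system.

When $(a_{ij})_{i,j\in K}$ is invertible, most of the next lemma is contained in [7, 18, 19, 6]. We include a proof because this submatrix may be singular.

**Lemma 3.1.**

1. *Problem (3.1) has a solution depending smoothly on $\tilde\sigma$. The $q_i$ and their derivatives in $s$ and $\tilde\sigma$ are $O(e^{-\delta|s|})$.*
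2. *Let $\phi=(\phi_i)_{i\in K}$ be bounded on $\mathbb R\times S^1$, with $-\Delta\phi_i=\sum_{j\in K}a_{ij}q_j\phi_j$ and $\int q_i\phi_i=0$. If $\ell\ge2$, then $\phi$ is a multiple of $w'$. If $\ell=1$, it is a combination of $w'$, $\partial_1v$ and $\partial_2v$.*

**Proof.** Within this proof, vectors and $A$ are restricted to $K$. Put
$$\Lambda^\gamma(x)=2\gamma\cdot x-x\cdot Ax=\Lambda(\sigma_{J_{\ell-1}}+x).$$
By strictness, $\Lambda^\gamma$ is positive at all vertices of the box $[0,\sigma_K]$ except $0$ and $\sigma_K$, where it vanishes. Hence $A$ is irreducible on $K$. For $\ell\ge2$, strictness also gives $\Lambda_K(\sigma)>0$, so the nonnegative vector $b=(2-\gamma_i)_{i\in K}$ is not zero.

**Step 1. Existence for $\tilde\sigma=\sigma$.** The function $\Lambda^\gamma$ is concave in each variable, so on the box it dominates the multilinear interpolation of its vertex values (compare [6]). This gives
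$$\Lambda^\gamma(x)\ge c\min(|x|_1,|\sigma_K-x|_1).$$
For $|K|=1$ the same bound follows from $\Lambda^\gamma(x)=a_{ii}x(\sigma_i-x)$.

Minimize
$$\sum_i\int q_i\log q_i+\frac12\int\Lambda^\gamma(M(s))\,ds$$
over densities $q_i\ge0$ of mass $\sigma_i$ with finite first moment. Translate so that $|M(0)|_1=\frac12|\sigma_K|_1$. The second term then dominates a multiple of $\sum\int|s|q_i$. The first is at least $-\epsilon\sum\int|s|q_i-C_\epsilon$ for every $\epsilon>0$.

So a minimizing sequence is tight and equi-integrable, and lower semicontinuity gives a minimizer. It is positive because $x\log x$ has slope $-\infty$ at zero. Its Euler–Lagrange equation is (3.1). In particular, $q_i$ is comparable to $e^{\gamma_is}$ at $-\infty$ and to $e^{-d_is}$ at $+\infty$.

**Step 2. Frequency zero.** Let $\phi$ in (2) be radial, and put $z_i=q_i^{-1}\int_{-\infty}^sq_i\phi_i$. Then $\phi_i=z_i'+w_i'z_i$, both $z$ and $z'$ are bounded, and
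$$(q_iz_i')'=\sum_ja_{ij}q_iq_j(z_i-z_j).$$
Multiplying by $z_i$, summing and integrating gives
$$\sum_i\int q_i(z_i')^2+\frac12\sum_{i,j}a_{ij}\int q_iq_j(z_i-z_j)^2=0.$$
By irreducibility all $z_i$ equal one constant, so $\phi$ is a multiple of $w'$.

**Step 3. Frequency $m\ge1$.** Put $\mathsf k_m=e^{-m|s|}/2m$. A Fourier coefficient $\phi$ of frequency $m$ satisfies $\phi=\mathsf k_m*A(q\phi)$. Iterating this gives $\phi=O(e^{\theta s})$ at $-\infty$ for every $\theta<1$.

The positive vector $\psi=e^{-s}(\gamma-w')$ satisfies
$$-\psi''+\psi=A(q\psi)+e^{-s}A(qb).$$
Hence $\psi\ge\mathsf k_1*A(q\psi)+\mathsf k_1*(e^{-s}A(qb))$. By the symmetry of $A$,
$$\int q\psi\cdot|\phi|\le\int q\psi\cdot \mathsf k_m*A(q|\phi|)\le\int q|\phi|\cdot\mathsf k_1*A(q\psi)\le\int q|\phi|\cdot\psi<\infty,$$
where $|\phi|$ is taken componentwise. So equality holds throughout.

The first equality says $|\phi|=\mathsf k_m*A(q|\phi|)$. By irreducibility, either $\phi\equiv0$ or no component of $\phi$ vanishes anywhere. Hence the space of solutions has dimension at most one. If $\phi\not\equiv0$, the other two equalities force $m=1$ and $b=0$. Then $\ell=1$ and the space is spanned by $\psi=-\partial_rv$. This proves (2).

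**Step 4. Smooth dependence.** The solution of
$$w(s)=\gamma s+\kappa-A\int_{-\infty}^s(s-s')q(s')\,ds'$$
depends smoothly on $(\gamma,\kappa)$. Near the solution of Step 1, each $w_i$ is concave and has negative slope at a fixed large $s$. So $q$ and its derivatives decay exponentially, uniformly in the parameters.

The masses are therefore smooth. They satisfy $\Lambda^\gamma=0$, because $\sum_i\int w_i'q_i=0$. A $\kappa$-derivative of $w$ that leaves the masses unchanged is bounded, so it is a multiple of $w'$ by Step 2. Hence the map from $\kappa$ to the masses is a submersion onto $\{\Lambda^\gamma=0\}$. A local section, smooth in $\gamma$, proves (1). $\square$

### 3.2 The approximate solutions and their parameters

Let $p$ range over a compact set $\mathcal D$ of configurations of distinct points. All estimates below are uniform on $\mathcal D$.

For each tower, take masses $\tilde\sigma^t\in\mathcal M$ near $\sigma^t$, and depths $\tau_i^t$ that are constant on levels, with $\tau^t/L$ near $T^t$. Let $\varepsilon_t=e^{-\tau^t_{(1)}}$ be the smallest scale. We omit $t$ when only one tower is involved.

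Fix a cutoff $\chi$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. In the chart at $p_t$, define for $i\in J$
$$\nu_i^t\,dV=N_i^t\,dy,\qquad N_i^t=\chi_i(y)\,\frac{q_i(\log|y|+\tau_i)}{2\pi|y|^2}.$$
Here $\chi_i=\chi(|y|/r_0)$ on the first level, and $\chi_i=\chi(|y|/r_0)\big(1-\chi(|y|/\varepsilon_t)\big)$ on the others. Put $\nu_i^t=0$ for $i\notin J$. The approximate solution is
$$U=AG\nu,\qquad\nu=\sum_t\nu^t.$$

We use the weight and norm
$$\omega=\sum_t\big(\varepsilon_t+d(\cdot,p_t)\big)^{-2},\qquad\|f\|_*=\|f/\omega\|_\infty.$$
Then
$$\nu_i\le C\omega,\qquad\int_M\omega\le CL,\qquad\|Gf\|_\infty\le CL^2\|f\|_*.\tag{3.2}$$

**Lemma 3.2.** *For large $L$, the parameters can be chosen as $C^1$ functions of $p$ such that, in $C^1(\mathcal D)$,*
$$\tilde\sigma^t=\sigma^t+O(1/L),\qquad\tau^t=LT^t+O(1),\tag{3.3}$$
*and the error $E_i=h_ie^{U_i-Lc_i}-\nu_i$ satisfies $\|E\|_*=O_{\exp}$.*

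**Proof.** Put $V_j(s)=-\int\max(s,s')q_j(s')\,ds'$. For $|y|=e^s\le r_0$ in the chart at $p_t$, Newton's formula for radial potentials gives
$$U_i=\sum_{j\in J}a_{ij}\big(\tilde\sigma_j\tau_j+V_j(s+\tau_j)\big)+\sum_{t'}(A\tilde\sigma^{t'})_iG^*(p_t,p_{t'})+O(|y|)+O_{\exp}.\tag{3.4}$$
The function $V_j$ approaches $-\tilde\sigma_js$ at $+\infty$ and a constant at $-\infty$, exponentially fast. By (3.1), $w_i-\gamma_is-\sum_{j\in I_\ell}a_{ij}V_j$ is constant for $i\in I_\ell$.

Fix $\eta>0$, small compared with $T_{(r)}$ and with the gaps $T_{(\ell)}-T_{(\ell+1)}$. The *window* of $i\in J$ is the set $\{|s+\tau_i|\le\eta L\}$. For the first level it also includes all smaller $s$. In this window, (3.4) gives
$$\log\frac{h_ie^{U_i-Lc_i}}{\nu_i}=\sum_{j\in J}a_{ij}\tilde\sigma_j\min(\tau_i,\tau_j)-2\tau_i-Lc_i+B_i^t(\tilde\sigma,p)+O_{\exp}.$$
Here $B_i^t$ equals $\log h_i(p_t)+\sum_{t'}(A\tilde\sigma^{t'})_iG^*(p_t,p_{t'})$ plus a smooth function of $\tilde\sigma^t$, and it does not depend on $L$.

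We therefore impose
$$H_i(\tilde\sigma^t,\tau^t/L)=c_i-B_i^t(\tilde\sigma,p)/L\qquad\text{whenever }\sigma_i^t>0.$$
By nondegeneracy, the implicit function theorem gives a solution satisfying (3.3). Then $E_i=O_{\exp}\,\nu_i$ in the window.

In the rest of the chart, put $z=\min(-s,\tau_{(1)})/L$. By (3.3) and (3.4),
$$(\varepsilon_t+|y|)^2h_ie^{U_i-Lc_i}\le Ce^{L(P_i(z)-c_i)}.$$
This is $O_{\exp}$: by Lemma 2.1 if $i\in J$, and because $H_i<c_i$ if $i\notin J$. Also $\nu_i=O_{\exp}\,\omega$ there. Outside the charts, $U=O(1)$, $\nu=0$ and $c_i>0$. $\square$

The translations of the first level are, for $b=1,2$,
$$\zeta_{tb,i}=\nu_i^t\,(\partial_bv_i)(y/\varepsilon_t)\quad(i\in I_1),\qquad\zeta_{tb,i}=0\quad(i\notin I_1).$$
Up to the cutoff, $\zeta_{tb,i}\,dV$ equals $\varepsilon_t\partial_bN_i^t\,dy$ for $i\in I_1$. Differentiating the radial potential gives
$$|G\zeta_{tb}|\le\frac{C\varepsilon_t}{\varepsilon_t+d(\cdot,p_t)}+O_{\exp},\qquad (AG\zeta_{tb})_i=(\partial_bv_i)(y/\varepsilon_t)+O_{\exp}\quad(i\in I_1,\ |y|\le r_0).\tag{3.5}$$
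Consequently,
$$\int_M\zeta_{ta}\cdot AG\zeta_{t'b}=\beta_t\,\delta_{tt'}\delta_{ab}+O_{\exp},\qquad C^{-1}\le\beta_t\le C.\tag{3.6}$$

**Lemma 3.3.** *For $|y|\le r_0$ in the chart at $p_t$,*
$$\varepsilon_t\,\partial_{y_b}U=AG\zeta_{tb}+O_{\exp},\qquad\varepsilon_t\,\partial_{t',b}U=-\delta_{tt'}AG\zeta_{tb}+O_{\exp}.$$
*Moreover $\varepsilon_t\int_M\big(|\nabla\zeta_{ta}|+|\partial_{t',b}\zeta_{ta}|\big)\le C$.*

**Proof.** On a level other than the first,
$$\varepsilon_t|\nabla N_j^t|\le C\,\frac{\varepsilon_t}{|y|}\,q_j(s+\tau_j)\,\omega,$$
and $|y|\ge\varepsilon_t/2$ on the support. At each point, one of the factors $\varepsilon_t/|y|$ and $q_j$ is exponentially small. So for all components,
$$\varepsilon_t\,\partial_bN^t\,dy=(\zeta_{tb}+O_{\exp}\,\omega)\,dV.$$
The derivative $\partial_{y_b}$ commutes with the logarithmic part of $G$, and the smooth part contributes $O(1)$. With (3.2), this gives the first formula.

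Moving $p_{t'}$ changes $y_{p_{t'}}$ at the rate $-e_b+O(|y|)$, and by (3.3) it changes the parameters at a bounded rate. Hence
$$\partial_{t',b}\nu\,dV=-\partial_bN^{t'}dy+O(\omega)\,dV.$$
For $t'\ne t$, the potential of the first term is $O(1)$ near $p_t$, by integration by parts. This gives the second formula. The last bound follows by scaling. $\square$

### 3.3 The reduction scheme

The following estimate is proved in Appendix A.

**Proposition 3.4.** *For large $L$, $p\in\mathcal D$ and $f\in C(M)^n$, the problem*
$$\phi=AG\Big(\nu\phi+f+\sum_{t,a}\lambda_{ta}\zeta_{ta}\Big),\qquad\int_M\zeta_{ta}\cdot\phi=0\quad\text{for all }t,a\tag{3.7}$$
*has a unique solution $(\phi,\lambda)\in C(M)^n\times\mathbb R^{2N}$. It satisfies $\|\phi\|_\infty+|\lambda|\le CL^3\|f\|_*$.*

**Proposition 3.5.** *For large $L$ there are $\phi$ and $\lambda$, of class $C^1$ in $p$, with $\|\phi\|_\infty+|\lambda|=O_{\exp}$ and $\int\zeta_{ta}\cdot\phi=0$, such that $u=U+\phi$ satisfies*
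$$u=AGF,\qquad F=\mu+\sum_{t,a}\lambda_{ta}\zeta_{ta},\qquad\mu_i=h_ie^{u_i-Lc_i}.\tag{3.8}$$

**Proof.** Equation (3.8) is (3.7) with
$$f(\phi)=Ee^\phi+\nu(e^\phi-1-\phi).$$
Suppose $\|E\|_*\le Ce^{-\delta L}$. On the ball $\|\phi\|_\infty\le e^{-\delta L/2}$ we have $\|f(\phi)\|_*\le Ce^{-\delta L}$, and $f$ has Lipschitz constant at most $Ce^{-\delta L/2}$.

Proposition 3.4 and the contraction principle give the solution. The same bounds show that the linearized problem is invertible, so the solution is $C^1$ in $p$. $\square$

## 4 The Finite-dimensional Problem and Proofs of the Main Results

### 4.1 Proof of Theorem 1.3

Let $\mathcal D$ be a compact connected smooth domain of configurations containing $\mathcal S$ in its interior. In case (1) this is possible because $\Phi\to+\infty$ at collisions. With $u$ from Proposition 3.5, put
$$\mathcal I(p)=\frac1{4\pi}\sum_{i,j}a^{ij}\int_M\nabla u_i\cdot\nabla u_j-\sum_i\int_Mh_ie^{u_i-Lc_i}.$$
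This is a $C^1$ function of $p$. It does not depend on the frames chosen at the points.

**Step 1. The multipliers.** Let $X=\partial_{y_b}$ for $|y_{p_t}|\le r_0$, with support in $|y_{p_t}|<2r_0$. From $\int\operatorname{div}(\mu_iX)=0$ and (3.8),
$$\sum_a\lambda_{ta}\int_M\zeta_{ta}\cdot Xu=\sum_i\int_M(\operatorname{div}X+X\log h_i)\mu_i+\int_MF\cdot Xu.$$
Both $\mu$ and $F$ differ from $\nu$ by $O_{\exp}$ in $L^1$. By (2.4) and Lemma 2.2, the right side equals $\partial_{t,b}\Phi(p)+o(1)$.

On the left, use Lemma 3.3 and (3.6) for $U$, and integrate by parts in the term containing $\phi$. This gives $\varepsilon_t\int\zeta_{ta}\cdot Xu=\beta_t\delta_{ab}+o(1)$. Hence, uniformly on $\mathcal D$,
$$\hat\lambda_{tb}:=\beta_t\lambda_{tb}/\varepsilon_t=\partial_{t,b}\Phi(p)+o(1).\tag{4.1}$$

**Step 2. The gradient of $\mathcal I$.** By (3.8),
$$\partial_{t',b}\mathcal I=\sum_{t,a}\lambda_{ta}\int_M\zeta_{ta}\cdot\partial_{t',b}u.$$
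Differentiating the orthogonality conditions gives
$$\varepsilon_t\int\zeta_{ta}\cdot\partial_{t',b}\phi=-\varepsilon_t\int\partial_{t',b}\zeta_{ta}\cdot\phi=O_{\exp}.$$
By Lemma 3.3, (3.6) and (4.1),
$$\nabla\mathcal I=-(\mathrm{Id}+o(1))\,\hat\lambda=-\nabla\Phi+o(1).\tag{4.2}$$
In particular, $\lambda=0$ at every critical point of $\mathcal I$.

**Step 3. Completing the proof.** In case (2), (4.2) and the Brouwer degree give critical points of $\mathcal I$ tending to $\mathcal S$. In case (1), (4.2) shows that $\mathcal I+\Phi$ has oscillation $o(1)$ on $\mathcal D$. So the maximum points of $\mathcal I$ on $\mathcal D$ approach $\mathcal S$, and they are interior.

At such a point, $u$ solves (1.2) with $c(u)=Lc$, and
$$\rho^L=2\pi\int_M\mu=2\pi\sum_t\sigma^t+O(1/L).$$
The convergence of $\mu$ and the pointwise estimate follow from (3.3), (3.4) and $\phi=O_{\exp}$. $\square$

### 4.2 Proof of Theorem 1.1

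Let $\mathcal Z$ be the set of $c$ for which $\mathcal T(c)$ contains a non-regular element. It is a semialgebraic cone. We use the dimension theory and Sard's theorem for semialgebraic sets [3].

For any tower and $K,K'\subset J$,
$$\Lambda_{K\cup K'}+\Lambda_{K\cap K'}=\Lambda_K+\Lambda_{K'}-2\,\sigma_{K\setminus K'}\cdot A\sigma_{K'\setminus K}.$$
Since all $a_{ij}>0$, the nonempty sets $K\subset J$ with $\Lambda_K=0$ form a chain.

Fix such a chain $J_1\subset\dots\subset J_r=J$; there are finitely many choices. By Lemma 2.1, the corresponding masses form a manifold of dimension $|J|-r$. The corresponding towers are obtained by choosing depths $T_{(1)}\ge\dots\ge T_{(r)}>0$, and they are strict when all these inequalities are strict. Regularity can fail in three ways.

- The tower is not strict. Such towers form a set of dimension at most $|J|-1$, and so do the possible vectors $(c_i)_{i\in J}$.
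- The tower is degenerate. Then $(c_i)_{i\in J}$ is a critical value of $(H_i)_{i\in J}$, so it lies in a set of dimension at most $|J|-1$.
- $H_j=c_j$ for some $j\notin J$. Then the $|J|+1$ numbers $c_i$, $i\in J\cup\{j\}$, lie in a set of dimension at most $|J|$.

Hence $\dim\mathcal Z\le n-1$.

Let $c\notin\mathcal Z$. For each chain, the elements of $\mathcal T(c)$ form a discrete semialgebraic set, so $\mathcal T(c)$ is finite. Theorem 1.2 gives (1)$\Rightarrow$(2). Case (1) of Theorem 1.3, along a sequence for which $p^L$ converges, gives (2)$\Rightarrow$(1). $\square$

### 4.3 Proofs of the corollaries

**Proof of Corollary 1.4.** Take any blowup sequence. Along a subsequence, all ratios $c_i^k/c_j^k$ converge in $[0,\infty]$. This divides $I$ into classes $C_1,\dots,C_m$, listed in decreasing order of magnitude. For $i\in C_\alpha$, put
$$\hat c_i=\lim c_i^k/L_\alpha^k,\qquad L_\alpha^k=\sum_{j\in C_\alpha}c_j^k.$$
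The vector $\hat c$ lies in a product of simplices of dimension $n-m$.

We claim that *a local mass $\sigma$ is determined by its support $J$, the classes, and $\hat c$.*

Suppose $\sigma_D$ is known, where $D=J\cap(C_1\cup\dots\cup C_{\alpha-1})$, and let $C=J\cap C_\alpha\neq\emptyset$. By (2.13), we may assume $T_i^k/L_\alpha^k\to\hat T_i\in(0,\infty)$ for $i\in C$. Put $K(z)=D\cup\{i\in C:\hat T_i\ge z\}$. By Step 3 of Section 2.4, $\Lambda_{K(z)}(\sigma)=0$ for all $z>0$.

The function
$$Q(x)=\hat c\cdot x+\frac12\int_0^\infty\Lambda_{K(z)}(\sigma_D+x)\,dz,\qquad x\in\mathbb R^C,$$
is strictly concave. By (2.12), $\sigma_C$ is its critical point. So if $x\ne\sigma_C$ and all $\Lambda_K(\sigma_D+x)\ge0$, then
$$\hat c\cdot x\le Q(x)<Q(\sigma_C)=\hat c\cdot\sigma_C.$$
Thus $\sigma_C$ is the unique maximizer of $\hat c\cdot x$ under these constraints. This proves the claim, and shows that $\sigma$ is a semialgebraic function of $\hat c$. With $m=1$, the same argument applies to every element of $\mathcal T(c)$.

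Let $\mathcal N$ consist of the sums $2\pi\sum_t\sigma^t$ of values of these functions, over all $N$ and all supports, when $m\ge2$, or when $m=1$ and $\hat c\in\mathcal Z$. In both cases $\hat c$ ranges over a set of dimension at most $n-2$. Outside $\mathcal N$, both implications follow from Theorem 1.1. $\square$

**Proof of Corollary 1.5.** By Theorem 1.2, each local mass is $(4,0)$, $(0,4)$, or a vector $\sigma\in(0,4]^2$ with $\Lambda(\sigma)=0$. By the claim just proved, all local masses of the third kind are equal. This gives necessity.

Conversely, fix such a $\sigma$. If $\sigma_1,\sigma_2<4$, take $T=(1,1)$. If some $\sigma_i=4$, which forces $a<\frac12$, give that component the greater depth. In both cases we get a strict tower. Let $c$ be its vector of heights.

The tower with mass $(4,0)$ and depth $c_1/2$ has $H_1=c_1$ and $H_2=(2a-1)_+c_1$. We check that $H_2<c_2$. This is clear for $a\le\frac12$. For $a>\frac12$ we have $c_i=(A\sigma)_i-2$, and
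$$c_2-(2a-1)c_1=(1-a)\big(\sigma_1+(1+2a)\sigma_2-4\big)>0,$$
because $4(\sigma_1+\sigma_2)=\sigma\cdot A\sigma<(\sigma_1+\sigma_2)^2$. The mass $(0,4)$ is treated symmetrically.

By Lemma 2.1, all three towers are regular elements of $\mathcal T(c)$, and Theorem 1.3 applies. $\square$

## Appendix A. Invertibility of the Linearized Operator

**Proof of Proposition 3.4.** Problem (3.7) is a compact perturbation of the identity on $C(M)^n\times\mathbb R^{2N}$, so it suffices to prove the estimate. Suppose it fails along a sequence $L\to\infty$, with
$$\|\phi\|_\infty+|\lambda|=1,\qquad L^3\|f\|_*\to0.$$
We pass to subsequences freely.

**Step 1. The multipliers are small.** Pairing (3.7) with $\zeta_{ta}$ gives
$$0=\int_MAG\zeta_{ta}\cdot\Big(\nu\phi+f+\sum_{t',b}\lambda_{t'b}\zeta_{t'b}\Big).$$
By (3.5), the term with $\nu\phi$ equals $\int\zeta_{ta}\cdot\phi+O_{\exp}=O_{\exp}$. The term with $f$ is $O(L\|f\|_*)$. So (3.6) gives $\lambda=o(L^{-2})$. By (3.2),
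$$\phi=AG(\nu\phi)+o(1/L)\quad\text{uniformly},\qquad\|\phi\|_\infty\to1.\tag{A.1}$$

**Step 2. The variations of mass are $O(1/L)$.** For $j$ in the support of $\sigma^t$, put
$$\xi_j^t=L\int_M\nu_j^t\phi_j,\qquad\Theta_j^t(x)=-\log\big(e^{-\tau_j^t}+d(x,p_t)\big).$$
Put $\xi_j^t=0$ for the other $j$. The rescaled densities lie in $L^{1+\delta}$ and decay like $|Y|^{-2-\delta}$. Hence
$$\sup_x\int_M|G(x,\cdot)-\Theta_j^t(x)|^2\,\nu_j^t\le C,$$
and therefore
$$G(\nu_j^t\phi_j)=L^{-1}\xi_j^t\,\Theta_j^t+O\big(\|\phi_j\|_{L^2(\nu_j^t)}\big)\quad\text{uniformly}.\tag{A.2}$$

Evaluate (A.1) at distance $e^{-\tau^t_{(r)}}$ from $p_t$. Since all $\xi^{t'}$ are $O(L)$, we get $L^{-1}\tau^t_{(r)}A\xi^t=O(1)$. The matrix $A$ is invertible, so $\xi^t$ is bounded.

We now fix $t$ and write $\xi$ for the limit of $\xi^t$.

**Step 3. The limits at the levels.** By elliptic estimates, $\phi(e^{-\tau_{(\ell)}}Y)$ converges locally uniformly for $Y\ne0$. Its components in $I_\ell$ satisfy the hypotheses of Lemma 3.1(2); the integrals vanish by Step 2. The orthogonality conditions exclude translations. So the limit is $\alpha_\ell w_i'(s)$ for $i\in I_\ell$, with $s=\log|Y|$ and some $\alpha_\ell\in\mathbb R$.

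We compute the same limit from (A.1). Let $j\in I_{\ell'}$, and write $y=e^{-\tau_{(\ell)}}Y$ and $y'=e^{-\tau_{(\ell')}}Y'$. The kernel $G-\min(\tau_{(\ell)},\tau_{(\ell')})$ converges in $L^2$ of the rescaled density. Up to a constant, its limit is $0$, $-\log|Y-Y'|$ or $-\log|Y'|$, according as $\ell'<\ell$, $\ell'=\ell$ or $\ell'>\ell$. Also
$$\int q_j'=0,\qquad-\int\max(s,s')\,q_j'(s')\,ds'=\int_s^\infty q_j.\tag{A.3}$$
The other points contribute $o(1)$, since their mass variations tend to zero. Hence, for $i\in I_\ell$,
$$\alpha_\ell w_i'(s)=\sum_{j\in J}a_{ij}\min(T_i,T_j)\xi_j+\alpha_\ell\sum_{j\in I_\ell}a_{ij}\int_s^\infty q_j+\sum_{\ell'>\ell}\alpha_{\ell'}(A\sigma_{I_{\ell'}})_i.$$
Letting $s\to\infty$, where $w_i'\to-d_i$, we obtain (2.2).

**Step 4. The linearized Pohozaev identities.** Let $Z_i=\nu_i^t\,w_i'(\log|y|+\tau_{(\ell)})$ for $i\in I_\ell$, and $Z_i=0$ otherwise. By (A.3), for all $j\in I$,
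$$(AGZ)_j=\sum_{i\in I_\ell}a_{ji}\int_{\log|y|+\tau_{(\ell)}}^\infty q_i+O_{\exp}\qquad(|y|\le r_0),$$
and $AGZ=O_{\exp}$ elsewhere.

For $j\in I_\ell$, the sum equals $w_j'+d_j$. Up to an error $O_{\exp}$ in $L^1(\nu_j^t)$, it equals $(A\tilde\sigma_{I_\ell})_j$ on the deeper levels and zero on the shallower ones.

Pair (A.1) with $Z$. The terms $\int\nu_j^tw_j'\phi_j$ cancel. After multiplication by $L$, we are left with
$$\sum_{j\in I_\ell}d_j\xi_j^t+\sum_{j\in J_{\ell-1}}(A\tilde\sigma_{I_\ell})_j\,\xi_j^t=o(1).$$
In the limit this is (2.3).

**Step 5. Conclusion.** By nondegeneracy, $\xi=0$ and $\alpha=0$ for every tower. Dominated convergence gives $\|\phi_j\|_{L^2(\nu_j^t)}\to0$. Since $|\Theta_j^t|\le CL$, (A.2) yields $\|G(\nu\phi)\|_\infty\to0$. This contradicts (A.1). $\square$
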